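\documentclass[12pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\proj}{\mathbb{P}}
\newcommand{\CH}{{\rm CH}}
\newcommand{\dlog}{\operatorname{dlog}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\D}{\mathcal{D}}

\begin{document}

\title[]{Higher Chow cycles and modular forms in every genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a very general curve of genus $g\geq 2$ has infinitely many independent indecomposable classes in $K_n$ for every $n\geq 2g-1$. The same construction gives higher Chow cycles on very general Jacobians of any dimension and on very general abelian varieties of dimension at most $6$. Their top infinitesimal invariants yield nonzero Teichm\"uller and Siegel modular forms, in the smallest possible K-theoretic degree. We also show that the Siegel Eisenstein series of genus $2$ and weight $4$ is the infinitesimal invariant of a higher Chow cycle.
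\end{abstract}

\maketitle

\section{Introduction}\label{sec: intro}

An early meeting point of higher K-theory and modular forms was Bloch's construction of elements in $K_2$ of elliptic curves (\cite{Bl}, \cite{Bei}). On the universal curve, their logarithmic derivatives are Eisenstein series of weight $3$. Two results suggest that little of this survives in large genus. Collino \cite{Co} and Green--Griffiths \cite{GG} showed that the regulator on $K_2$ of a very general curve of genus $g\geq 2$ is trivial up to torsion. More recently, Ma \cite{Ma} attached Siegel modular forms to higher Chow cycles of type $(2,3-g)$ on generic abelian varieties of dimension $g\leq 3$. He pointed out that Nori's calculation \cite{No} rules out an analogue for larger $g$, apart from $0$-cycles and divisors.

Both results concern invariants of first order. The aim of this paper is to show that the picture changes when the K-theoretic degree grows with the genus.

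We use rational coefficients, and consider cycles $Z\in \CH^n(X,n)$. At the generic point of $X$, such a cycle is a sum of Milnor symbols, so it has an absolute differential form $\dlog Z$. When $X$ is a curve or an abelian variety over a field $k$, this form has components
\begin{equation*}
\delta_p(Z)\in \Omega^{n-p}_{k/\Q}\otimes H^0(X,\Omega^p_{X/k}),
\end{equation*}
the \textit{infinitesimal invariants} of $Z$. For $p\geq 1$ they vanish on symbols of constants. By the \textit{number of moduli} of a complex curve we mean the transcendence degree over $\Q$ of its moduli point.

\begin{theorem}\label{thm: intro curve}
Let $C$ be a smooth projective complex curve of genus $g\geq 2$.

(1) If $C$ is very general, the image of $\delta_1$ on $\CH^n(C,n)$ is zero for $n\leq g$, and has infinite dimension over $\Q$ for every $n\geq 2g-1$. In the latter range, the group $K_n(C)/K_0(C)\cdot K_n(\C)$ has infinite rank.

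(2) If $C$ is any curve with at least $2g-2$ moduli, then $\delta_1$ is nonzero on $\CH^n(C,n)$ for all large $n$.
\end{theorem}

Thus the vanishing for $K_2$ does not persist in higher degree. Part (1) is essentially the case $p=1$ of our main result.

\begin{theorem}[cf.~Theorem \ref{thm: main}]\label{thm: intro main}
Let $A$ be one of the following:
\begin{itemize}
\item the Jacobian of a very general curve of genus $g\geq 2$, with $\mu=3g-3$;
\item a very general principally polarized abelian variety of dimension $2\leq g\leq 6$, with $\mu=g(g+1)/2$.
\end{itemize}
We regard $A$ as a variety over the algebraic closure of its field of moduli. Then, for every $1\leq p\leq g$, the image of $\delta_p$ on $\CH^n(A,n)$ with $n=\mu-g+2p$ has infinite dimension over $\Q$. For $p=g$ this degree is optimal: $\delta_g$ vanishes on $\CH^n(A_{\C},n)$ for all $n<\mu+g$.
\end{theorem}

For $p=g$, the invariants are multivalued algebraic modular forms. They are Teichm\"uller forms of weight $14$ in the first case and Siegel forms of weight $g+2$ in the second. Symmetrizing over the branches as in \cite{Ma}, we obtain nonzero meromorphic modular forms with bounded poles (Proposition \ref{prop: modular}). By the optimality of the degree, the cycles are not sums of products of constants with cycles of lower degree. The full version of the theorem covers a class of generalized Prym varieties.

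The modular forms of \cite{Ma} necessarily have poles when $g\geq 2$. Ours can be holomorphic.

\begin{theorem}\label{thm: intro Eisenstein}
The very general principally polarized abelian surface $A$ has a cycle $Z\in \CH^5(A,5)$ such that $\delta_2(Z)$ is a nonzero constant multiple of the Siegel Eisenstein series $\psi_4$ of weight $4$.
\end{theorem}

Let us explain the idea. A symbol $\{f,z\}$ of two functions on a curve fails to extend over the curve because of its tame symbols $t_1,\dots,t_m\in k^{\times}$. The usual remedy is to require them to be roots of unity, which makes the curve special. We leave them transcendental and multiply by all of them. Since $\{t,t\}=0$, the symbol
\begin{equation*}
\{t_1,\dots,t_m,f,z\}
\end{equation*}
is unramified for a trivial reason. We then have to show that it is nonzero, and to obtain cycles on the Jacobian from the powers of $\{f,z\}$. For the first task we study deformations of the curve which fix the $t_j$. For the second we adjoin logarithms of the $t_j$ to the coefficients of motivic cohomology. Finally, we let two zeros of $f$ collide. This produces poles of the invariant outside any given divisor of the moduli space, and hence infinite rank.

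We do not settle the following problems.
\begin{itemize}
\item Does Theorem \ref{thm: intro main} hold for very general abelian varieties of dimension $g\geq 7$? Our method needs a parametrization by covers of $\proj^1$.
\item What is the first degree $n$ with $\delta_1\neq 0$ in Theorem \ref{thm: intro curve} (1)? Our bounds determine it only for $g=2$.
\item Do the other holomorphic Siegel Eisenstein series come from cycles?
\end{itemize}

Several ingredients come from earlier work. Symbols whose tame symbols are roots of unity are studied in \cite{DJZ} and \cite{DK}. The deformations with fixed tame symbols are familiar from integrable systems (\cite{DM}, \cite{GK}). In the work of Goncharov and Kenyon \cite{GK}, the $t_j$ are the Casimirs of a system whose spectral curves lie in a toric surface, and this picture suggested our construction. The algebra of logarithms is a form of the logarithm motive (see \cite{Ay} \S 3.6). The use of Betti coordinates to find torsion points is standard (see \cite{ACZ}). Fakhruddin \cite{Fa} used Prym varieties and invariants of higher order to study ordinary cycles on generic abelian varieties of dimension $4$ and $5$.

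\section{Infinitesimal invariants}\label{sec: invariants}

In this section we define the invariants, relate them to modular forms, and prove the vanishing assertions of \S \ref{sec: intro}.

Throughout the paper, $k$ is an algebraically closed subfield of $\C$ and $\Omega^s_k=\wedge^s\Omega^1_{k/\Q}$. A point of a moduli space is \textit{very general} if it lies on no proper subvariety defined over $\Qb$. The algebraic closure in $\C$ of its field of moduli is called its \textit{moduli field}.

\subsection{Cycles of type $(n,n)$}\label{ssec: cycles}

Let $X$ be smooth over $k$. We have $\CH^n(X,n)=H^n(X,\Q(n))$, and the associated Zariski sheaf is the rational Milnor K-sheaf (\cite{MVW}, \cite{Ke}). Hence there is a map
\begin{equation*}
\dlog \colon \CH^n(X,n)\to H^0(X,\Omega^n_{X/\Q}),
\end{equation*}
compatible with pullback, which sends $\{f_1,\dots,f_n\}$ to $\dlog f_1\wedge\cdots\wedge\dlog f_n$. The sheaf $\Omega^n_{X/\Q}$ is filtered by $F^s=\Omega^s_k\wedge\Omega^{n-s}_{X/\Q}$, with graded pieces $\Omega^s_k\otimes\Omega^{n-s}_{X/k}$.

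If $X$ is a projective curve, then $F^{n-1}$ is the whole sheaf. We define $\delta_1(Z)$ as the class of $\dlog Z$ modulo $F^n$.

Let $X=A$ be an abelian variety and put $H=H^0(A,\Omega^1_{A/k})$. The operator $[2]^{\ast}$ acts on $\Omega^{n-p}_k\otimes\wedge^pH$ by $2^p$. Therefore $H^0(A,\Omega^n_{A/\Q})$ is the sum of its eigenspaces. The $2^p$-eigenspace lies in $F^{n-p}$ and embeds in $\Omega^{n-p}_k\otimes\wedge^pH$. We define $\delta_p(Z)$ as the image of the $2^p$-component of $\dlog Z$. It commutes with pullback by homomorphisms. If $\dlog Z\in F^{n-p}$, it is the class of $\dlog Z$ modulo $F^{n-p+1}$.

By applying a rational polynomial in $[2]^{\ast}$ to $Z$, we can remove all other components of $\dlog Z$. It follows that every value of $\delta_1$ on a Jacobian is, by restriction, a value of $\delta_1$ on the curve.

\subsection{Modular forms}\label{ssec: modular}

Let $M$ be the moduli space of principally polarized abelian varieties of dimension $g$, or that of curves of genus $g$, with a full level structure of level $\geq 3$. We put $\mu=\dim M$, and write $\LL$ for the determinant of the Hodge bundle. Then $K_M\otimes\LL\simeq\LL^{\otimes\kappa}$, where $\kappa=g+2$ in the first case and $\kappa=14$ in the second (\cite{HM}). Rational sections of $\LL^{\otimes j}$ are the meromorphic Siegel, respectively Teichm\"uller, modular forms of weight $j$.

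Let $k$ be the algebraic closure of $\Qb(M)$ and $A/k$ be the generic abelian variety. A cycle $Z\in\CH^{\mu+g}(A,\mu+g)$ spreads out over a connected finite etale cover $S\to U$ of a Zariski open set $U\subset M$, say of degree $d$. Then $\dlog Z$ is a form of top degree on the total space, and $\delta_g(Z)$ is a section of $\LL^{\otimes\kappa}$ over $S$. Following \cite{Ma}, we let $f_Z^{(i)}$ be the $i$-th elementary symmetric function of its $d$ branches.

\begin{proposition}\label{prop: modular}
The section $f_Z^{(i)}$ is a meromorphic modular form of weight $i\kappa$. It is holomorphic over $U$ and has poles of order at most $i$ along $M-U$. If $\delta_g(Z)\neq 0$, then $f_Z^{(d)}\neq 0$.
\end{proposition}

\begin{proof}
Let $S^+$ be the normalization of $M$ in $S$. We work over a general point of a divisor $D\subset M-U$, with reduced inverse image $D^+\subset S^+$. The abelian scheme is smooth there, and the $\dlog$ of a symbol has at most a simple pole along any divisor. Hence $\delta_g(Z)$ is a section of $K_{S^+}(D^+)\otimes\LL$, which is the pullback of $K_M(D)\otimes\LL$. This bounds the poles. The form $f_Z^{(d)}$ is the norm of $\delta_g(Z)$.
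\end{proof}

\subsection{Vanishing in low degree}\label{ssec: vanishing}

\begin{proposition}\label{prop: vanishing}
Let $k=\C$.

(1) For a very general curve of genus $g\geq 2$, we have $\delta_1=0$ if $n\leq g$.

(2) For $A$ as in Theorem \ref{thm: intro main}, we have $\delta_g=0$ if $n<\mu+g$.
\end{proposition}

\begin{proof}
Put $\Phi=\delta_p(Z)$ and $s=n-p$. Since $\Phi$ lifts to a section of $F^s$, it is killed by the connecting map of $F^s/F^{s+2}$. This means that
\begin{equation}\label{eqn: Koszul}
\sum_{i=0}^s(-1)^i\,{\rm KS}(\xi_i)\cdot\Phi(\xi_0,\dots,\widehat{\xi_i},\dots,\xi_s)=0
\end{equation}
in $H^1(\Omega^{p-1})$ for all derivations $\xi_i$ of $\C$, where ${\rm KS}$ is the Kodaira--Spencer map.

(1) For $x\in C$, let $e_x\in H^0(K_C)^{\vee}=H^1(\mathcal{O}_C)$ be the evaluation at $x$ in a local coordinate. The Schiffer variation $\theta_x\in H^1(T_C)$ acts by $\omega\mapsto e_x(\omega)e_x$. The map ${\rm KS}$ is surjective, and the $\theta_x$ with $x$ outside any given finite set span $H^1(T_C)$. Hence the derivations lying over these $\theta_x$ span all derivations.

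Suppose $\Phi\neq 0$ and $s<g$. We can choose $\xi_1,\dots,\xi_s$ successively so that $\omega=\Phi(\xi_1,\dots,\xi_s)\neq 0$, ${\rm KS}(\xi_i)=\theta_{x_i}$, and the $e_{x_i}$ are independent. Take $\xi_0$ over $\theta_{x_0}$ for a general point $x_0$. Then $e_{x_0},\dots,e_{x_s}$ are independent, so \eqref{eqn: Koszul} gives $e_{x_0}(\omega)=0$. This is absurd.

(2) The action of $H^1(T_A)$ on the line $\wedge^gH$ is faithful. Thus, with $\Phi$ regarded as an element of $\Omega^s_{\C}$, the equation \eqref{eqn: Koszul} says that $q\wedge\Phi=0$ for all $q$ in the image of the transpose of ${\rm KS}$. This image has dimension $\mu$. Hence $\Phi=0$ if $s<\mu$.
\end{proof}

\section{The main construction}\label{sec: construction}

In this section we attach cycles on the Jacobian to an arbitrary pair of functions on a curve. In \S \ref{ssec: variation} we give a criterion for the nonvanishing of their invariants.

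\subsection{Logarithms of constants}\label{ssec: log}

We work in the stable symmetric monoidal $\infty$-category of big Voevodsky motives over $k$ with rational coefficients. For an object $\RR$, we write $H^i(Y,\RR(j))={\rm Hom}(M(Y),\RR(j)[i])$.

\begin{lemma}\label{lem: log}
Let $t_1,\dots,t_m\in k^{\times}\otimes\Q$. There exist a commutative algebra $\RR$, with unit $e\colon\Q\to\RR$, and a morphism $\rho\colon\RR\to\Q(m)[m]$ such that $e(t_j)=0$ in $H^1(k,\RR(1))$ for every $j$ and $\rho\circ e=\pm\{t_1,\dots,t_m\}$.
\end{lemma}

\begin{proof}
By taking tensor products, we may assume $m=1$. Put $P=\Q(-1)[-1]$. The transposition acts on $P\otimes P$ by $-1$, so the free commutative algebra on $P$ is $R=\Q\oplus P$. The two morphisms $t,0\colon P\to\Q$ give two $R$-algebra structures $\Q_t$, $\Q_0$ on $\Q$. We set
\begin{equation*}
\RR=\Q_t\otimes_R\Q_0.
\end{equation*}
The two maps $R\to\RR$ are homotopic, so $e(t)=0$.

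The fiber of $R\to\Q_0$ is a graded $R$-module concentrated in symmetric degree $1$, and hence is $P\otimes\Q_0$. We apply $\Q_t\otimes_R-$ to the $R$-linear map $P\otimes\Q_0\to R$. The result is a morphism $P\otimes\RR\to\Q$. Its restriction to $P$ is the composition $P\to R\to\Q_t$, which is $t$. This gives $\rho$.
\end{proof}

\subsection{Cycles on the Jacobian}\label{ssec: Jacobian}

Let $X$ be a smooth projective curve of genus $h\geq 1$ over $k$, with Jacobian $J$. Let $f,z\in k(X)^{\times}\otimes\Q$. We choose $t_1,\dots,t_m\in k^{\times}\otimes\Q$ whose span contains all tame symbols of $\{f,z\}$, and put
\begin{equation*}
\tau=\dlog t_1\wedge\cdots\wedge\dlog t_m.
\end{equation*}
Let $\eta\in\Omega^1_k\otimes\Omega^1_{k(X)/k}$ be the class of $\dlog f\wedge\dlog z$ modulo $F^2$.

\begin{proposition}\label{prop: construction}
Suppose that $\sigma\in\Omega^1_k\otimes H^0(K_X)$ satisfies $\tau\wedge\sigma=\tau\wedge\eta$. Then for every $p\geq 1$ there is a cycle $Z\in\CH^{m+2p}(J,m+2p)$ with
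\begin{equation*}
\delta_p(Z)=\tau\wedge\sigma^p \; \in \; \Omega^{m+p}_k\otimes\wedge^pH^0(K_X).
\end{equation*}
\end{proposition}

\begin{proof}
Let $X^{\circ}\subset X$ be a nonempty open set on which $f$ and $z$ are units, and put $\alpha=\{f,z\}\in H^2(X^{\circ},\Q(2))$. We have the localization sequence
\begin{equation*}
H^2(X,\RR(2))\to H^2(X^{\circ},\RR(2))\to\bigoplus_{x\notin X^{\circ}}H^1(k,\RR(1)).
\end{equation*}
The residues of $e(\alpha)$ are the images of the tame symbols, which vanish by Lemma \ref{lem: log}. Hence $e(\alpha)$ extends to a class $\tilde{\alpha}\in H^2(X,\RR(2))$. Using the multiplication of $\RR$, we define
\begin{equation*}
Y=\rho\Bigl(\bigl(\textstyle\sum_{i=1}^h{\rm pr}_i^{\ast}\tilde{\alpha}\bigr)^p\Bigr) \; \in \; H^{m+2p}(X^h,\Q(m+2p)).
\end{equation*}
This class is symmetric, and its restriction to $(X^{\circ})^h$ is
\begin{equation*}
\pm\{t_1,\dots,t_m\}\cdot\bigl(\textstyle\sum_i{\rm pr}_i^{\ast}\alpha\bigr)^p.
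\end{equation*}
Therefore $\dlog Y\in F^{m+p}$. Up to sign, its class modulo $F^{m+p+1}$ is
\begin{equation*}
\tau\wedge\bigl(\textstyle\sum_i{\rm pr}_i^{\ast}\eta\bigr)^p=\tau\wedge\bigl(\textstyle\sum_i{\rm pr}_i^{\ast}\sigma\bigr)^p=\pi^{\ast}(\tau\wedge\sigma^p),
\end{equation*}
where $\pi\colon X^h\to J$ is the Abel--Jacobi map. Over an open set of $J$, the map $\pi$ is an etale Galois cover with group $\mathfrak{S}_h$. Thus $\pi^{\ast}\pi_{\ast}Y=h!\,Y$ at the generic point, and we can take $Z=\pm\pi_{\ast}Y/h!$.
\end{proof}

\subsection{Variation of the symbol}\label{ssec: variation}

Now let $(X,f,z)$ vary over a smooth complex variety $B$. We assume that $z\colon X\to\proj^1$ is a family of covers of constant ramification type, whose critical points outside $z^{-1}\{0,\infty\}$ are simple. We also assume that $f$ is a unit at all zeros, poles and critical points of $z$.

A tangent vector $\xi$ of $B$ has a unique meromorphic lift $\tilde{\xi}$ along the fiber with $\tilde{\xi}z=0$. By contracting $\dlog f\wedge\dlog z$ with $\tilde{\xi}$, we find that
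\begin{equation}\label{eqn: eta}
\eta(\xi)=(\tilde{\xi}\log f)\cdot\dlog z
\end{equation}
as a meromorphic form on the fiber.

\begin{lemma}\label{lem: local}
(1) At a critical point $r$ with $u=z(r)\neq 0,\infty$, the form $\eta(\xi)$ is regular, with value $-\xi(\log u)\cdot(\dlog f)(r)$.

(2) At a zero or pole $y$ of $z$, it has at most a simple pole, with residue ${\rm ord}_y(z)\cdot\xi(\log f(y))$.

(3) Near any other point, suppose that $f$ is a unit times $P(z)^a$, where $P$ is a monic polynomial with coefficients holomorphic on $B$. Then $\eta(\xi)$ is regular if $\xi$ kills these coefficients. If $P=z-z(x)$, then $\eta(\xi)$ has at most a simple pole at $x$, with residue $-a\,\xi(\log z(x))$.
\end{lemma}

\begin{proof}
In (1) we use the coordinate $s$ with $s^2=z-u$. Then $\tilde{\xi}s=-\xi(u)/2s$ and $\dlog z=2s\,ds/z$, which gives the value. In (2) and (3), a root of $z^{\pm 1}$, respectively $z$ itself, is a local coordinate killed by $\tilde{\xi}$. The assertions then follow from \eqref{eqn: eta}.
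\end{proof}

Suppose moreover that the zeros and poles of $f$ are disjoint sections of the family, and that $t_1,\dots,t_m$ are units on $B$ whose span contains the tame symbols. At a point of $B$ where $\tau\neq 0$, let $N$ be the common kernel of the $\dlog t_j$.

The residues in Lemma \ref{lem: local} are the logarithmic derivatives of the tame symbols. Hence $\eta(\xi)$ is holomorphic for $\xi\in N$. Any linear extension $\sigma$ of $\eta|_N\colon N\to H^0(K_X)$ to the whole tangent space satisfies $\tau\wedge\sigma=\tau\wedge\eta$. The product $\tau\wedge\sigma^p$ does not depend on the extension, and is a regular section on the locus $\tau\neq 0$. We have
\begin{equation}\label{eqn: criterion}
\tau\wedge\sigma^p\neq 0 \quad\Longleftrightarrow\quad {\rm rank}(\eta|_N)\geq p.
\end{equation}
If the data are defined over $\Qb$ and $\Qb(B)$ is embedded in $k$, then the value of this section at the generic point is in the image of $\delta_p$ by Proposition \ref{prop: construction}.

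\section{Curves with many moduli}\label{sec: many moduli}

In this section we give a first application, with no control on the degree. Theorem \ref{thm: intro curve} (2) follows from the case $p=1$ of the next statement by \S \ref{ssec: cycles}.

\begin{theorem}\label{thm: many moduli}
Let $1\leq p\leq g$, and let $C$ be a complex curve of genus $g\geq 2$ with at least $2g-3+p$ moduli. Then $\delta_p$ is nonzero on $\CH^n(J(C),n)$ for all large $n$.
\end{theorem}

\begin{proof}
Let $M$ be the moduli space of curves with level structure, and $Y\subset M$ be the smallest subvariety over $\Qb$ containing $[C]$. It is smooth at $[C]$, of codimension $c\leq g-p$. Let $Q=H^1(T_C)/T_{[C]}Y$ be its normal space.

For $c$ general points $r_1,\dots,r_c$ of $C$, the Schiffer variations $\theta_{r_j}$ form a basis of $Q$, and the evaluations $e_{r_j}$ are independent. We take a function $z$ of large degree $d$ with simple critical points at these points. After perturbing $z$ and the points, we may assume that $z$ is simply branched and is unramified over $0$ and $\infty$. Let $r_1,\dots,r_b$ be all its critical points, where $b=2g-2+2d$.

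The values $u_j=z(r_j)$ are local coordinates on the Hurwitz space $\HH$. The Kodaira--Spencer class of $\partial/\partial u_j$ is $\theta_{r_j}$, suitably normalized. These classes span $H^1(T_C)$ because $b>4g-4$. Thus $\HH\to M$ is smooth at $(C,z)$.

Given $\lambda_1,\dots,\lambda_b\in\C^{\times}$, we choose a function $f$ which is a unit at the $r_j$ and on $z^{-1}\{0,\infty\}$, has $\nu>2g-2$ distinct zeros and poles, and satisfies $(\dlog f)(r_j)=\lambda_j$ in fixed local coordinates. Let $B$ be the space of triples $(C,z,f)$ with the same multiplicities, with the zeros and poles labeled. It is defined over $\Qb$. No nonzero holomorphic form vanishes at $\nu$ points, so Abel's condition on the divisor of $f$ is smooth of codimension $g$. Hence $B$ is smooth over $\HH$, and
\begin{equation*}
\dim B=b+(\nu-g)+1=g-1+2d+\nu=h^0(K_C(D)),
\end{equation*}
where $D$ is the reduced divisor of zeros and poles of $z$ and $f$.

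By Lemma \ref{lem: local}, $\eta$ maps the tangent space of $B$ to $H^0(K_C(D))$. If $\eta(\xi)=0$, then $\xi(u_j)=0$ for all $j$, so $\xi$ deforms only $f$. Then $\xi=0$ by \eqref{eqn: eta}. Hence $\eta$ is an isomorphism.

We take for $t_1,\dots,t_m$ all the tame symbols but one. They span the remaining one by Weil reciprocity. Since $\eta$ is an isomorphism, we have $\tau\neq 0$ and $\eta\colon N\simeq H^0(K_C)$. By Lemma \ref{lem: local} (1), the Kodaira--Spencer map $N\to Q$ becomes
\begin{equation*}
\omega\mapsto-\sum_{j=1}^b\lambda_j^{-1}u_j\,e_{r_j}(\omega)\,\theta_{r_j}.
\end{equation*}
The sum of the first $c$ terms is surjective. So the whole map is surjective if $\lambda_1=\cdots=\lambda_c$ is small enough and the other $\lambda_j$ are $1$. We fix such $f$.

Let $B_Y$ be the component of the inverse image of $Y$ through $(C,z,f)$. At this point it is smooth over $Y$ and transverse to $N$. Hence $\tau$ remains nonzero on $B_Y$, and $N$ meets the tangent space of $B_Y$ in dimension $g-c\geq p$. By \eqref{eqn: criterion}, the section $\tau\wedge\sigma^p$ is nonzero on $B_Y$.

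We extend the embedding $\Qb(Y)\subset\C$ given by $[C]$ to $\Qb(B_Y)$. Proposition \ref{prop: construction} now gives a cycle on $J(C)$ with $\delta_p\neq 0$. We raise its degree by multiplying by complex numbers which are algebraically independent over $\Qb(B_Y)$.
\end{proof}

\section{Reflection covers}\label{sec: reflection}

In this section we state the full version of Theorem \ref{thm: intro main}, and deduce Theorem \ref{thm: intro main} and Theorem \ref{thm: intro curve} (1) from it. The proof is postponed to \S \ref{sec: proof}.

\subsection{The statement}\label{ssec: statement}

Let $G$ be a finite group. Let $V$ be a representation of $G$ over $\Q$ which is generated by one vector $v$ and satisfies $V^G=0$.

\begin{definition}
A connected $G$-Galois cover $z\colon X\to\proj^1$ is a \textit{reflection cover} if, over each branch point $u_1,\dots,u_b$ other than $0$ and $\infty$, the inertia groups have order $2$ and act on $V$ by reflections. It is \textit{generic} if the ratios $u_1/u_b,\dots,u_{b-1}/u_b$ are algebraically independent over $\Q$.
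\end{definition}

No condition is imposed over $0$ and $\infty$. We put $\mu=b-1$, and let $k$ be the algebraic closure of the field generated by the ratios. After rescaling $z$, the cover is defined over $k$.

We choose a $G$-stable lattice $\Lambda\subset V$, and let $A$ be the identity component of $(J(X)\otimes\Lambda)^G$. Put $g=\dim A$. Let $d_0$ and $d_{\infty}$ be the dimensions of the subspaces of $V$ fixed by an inertia group over $0$ and $\infty$ respectively. The sheaf $(z_{\ast}V)^G$ on $\proj^1$ has Euler characteristic $d_0+d_{\infty}-b$, and has no $H^0$ or $H^2$. Hence
\begin{equation}\label{eqn: genus}
2g=b-d_0-d_{\infty}.
\end{equation}

\begin{theorem}\label{thm: main}
Let $A/k$ be attached to a generic reflection cover. Assume that $g\geq 2$ and that $A$ cannot be defined over $\Qb$. Then, for $1\leq p\leq g$ and $n=\mu-g+2p$, the image of $\delta_p$ on $\CH^n(A,n)$ has infinite dimension over $\Q$.
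\end{theorem}

\subsection{Jacobians and Prym varieties}\label{ssec: examples}

\begin{example}\label{ex: Jacobian}
Let $C$ be a very general curve of genus $h\geq 2$. The map
\begin{equation*}
C^h\to J(C),\qquad (p_i)\mapsto p_1+\cdots+p_{h-1}-(h-1)p_h
\end{equation*}
is generically etale, so it sends some tuple of distinct points to a torsion point. This gives a function $z$ on $C$, defined over the moduli field, with exactly $h$ distinct zeros and poles.

The form $\dlog z$ has $3h-2$ zeros, so $z$ has $b\leq 3h-2$ critical values in $\C^{\times}$. On the other hand, $C$ is defined over the algebraic closure of the field generated by their ratios, and $C$ has $3h-3$ moduli. Therefore $b=3h-2$, the ratios are algebraically independent, and the local monodromy at each $u_j$ is a transposition.

Let $X$ be the Galois closure and $V$ be the permutation representation modulo constants. This is a generic reflection cover with $\mu=3h-3$, and $A$ is isogenous to $J(C)$.
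\end{example}

\begin{example}\label{ex: Prym}
With $(C,z)$ as above, let $\widetilde{C}\to C$ be a connected double cover branched at $2\nu\geq 0$ points which are algebraically independent over the moduli field of $C$. Let $X$ be the Galois closure of $\widetilde{C}\to\proj^1$. Let $V$ be the part of the permutation representation which is odd under the covering involution.

Up to sign, $V$ has a basis indexed by the sheets of $z\colon C\to\proj^1$. The monodromy at an old branch point exchanges two basis vectors, and that at a new one changes the sign of one. Thus we have a generic reflection cover with $\mu=3h-3+2\nu$. Here $A$ is isogenous to the Prym variety, of dimension $h-1+\nu$.

The Prym map is dominant onto the moduli space of abelian fourfolds of type $(1,2,2,2)$ for $(h,\nu)=(3,2)$ (\cite{NR}, \cite{BCV}). It is dominant onto that of principally polarized fivefolds for $(h,\nu)=(6,0)$ (Wirtinger, see \cite{Bea}). In these cases $\mu=10$ and $\mu=15$ respectively.
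\end{example}

\begin{example}\label{ex: E6}
Let $G=W(E_6)$ and $V$ be its reflection representation. Consider the $G$-covers of $\proj^1$ with $24$ branch points whose local monodromies are reflections. Then $A$ is isogenous to Kanev's Prym--Tyurin variety, a principally polarized sixfold. By the main theorem of \cite{ADFIO}, the map from the $21$-dimensional Hurwitz space of these covers to the moduli space of such sixfolds is dominant. We take a very general cover and move two branch points to $0$ and $\infty$. This gives a generic reflection cover with $\mu=21$.
\end{example}

\begin{proof}[Proof of Theorem \ref{thm: intro main}]
The conclusion of Theorem \ref{thm: main} is invariant under isogeny and under automorphisms of $\C$, and the latter permute the very general points transitively. Example \ref{ex: Jacobian} covers the Jacobians, hence also the abelian varieties with $g=2,3$. Examples \ref{ex: Prym} and \ref{ex: E6} cover $g=4,5,6$. In each case $\mu$ is the dimension of the moduli space, so $k$ is the moduli field. The optimality is Proposition \ref{prop: vanishing} (2).
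\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: intro curve} (1)]
The vanishing is Proposition \ref{prop: vanishing} (1). Theorem \ref{thm: intro main} with $p=1$ gives the case $n=2g-1$ by \S \ref{ssec: cycles}. For larger $n$, we multiply by constants algebraically independent over $k$. Finally, $\CH^n(C,n)$ is the weight $n$ part of $K_n(C)$. An element of it which lies in $K_0(C)\cdot K_n(\C)$ is constant at the generic point of $C$, and so is killed by $\delta_1$.
\end{proof}

\section{Proof of Theorem \ref{thm: main}}\label{sec: proof}

We keep the notation of \S \ref{ssec: statement}. We spread out the cover over a smooth irreducible affine variety $\HH$ over $\Qb$, on which the ratios $u_j/u_b$ are etale coordinates. Thus $k$ is the algebraic closure of $\Qb(\HH)$. Let $\mathcal{A}\to\HH$ be the resulting abelian scheme. We will construct a cycle whose invariant is unbounded near a point of $\HH(\C)$. The construction applies however small $\HH$ is.

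\subsection{Good divisors}\label{ssec: good}

In this subsection $X$ and $A$ denote the fibers over a point of $\HH(\C)$. Since $\sum_{\gamma}\gamma v=0$, the $\Lambda$-valued divisor
\begin{equation*}
D(y)=\sum_{\gamma\in G}\gamma y\otimes\gamma v,\qquad y\in X,
\end{equation*}
has degree $0$. Here we take $v\in\Lambda$. After replacing $v$ by a multiple, the class of $D(y)$ defines a morphism $\phi\colon X\to A$.

We fix a $G$-invariant inner product on $V$, and identify $H^0(A,\Omega^1)$ with
\begin{equation*}
H=(H^0(K_X)\otimes V)^G
\end{equation*}
in such a way that $\phi^{\ast}\omega=\langle\omega,v\rangle$. The map $\phi^{\ast}$ is injective because $v$ generates $V$.

We extend $D$ and $\phi$ additively to effective divisors $x=x_1+\cdots+x_g$. Let $\omega_x$ be the unique $V$-valued meromorphic form with simple poles, residue divisor $D(x)$ and purely imaginary periods. It is $G$-invariant and additive in $x$, and away from its poles it depends real-analytically on $x$ and on the cover.

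Let $\mathcal{S}\to\HH$ be the relative $g$-th symmetric product. Let $\D\subset\mathcal{S}$ be the locus of divisors $2x_1+x_3+\cdots+x_g$ with $x_1,x_3,\dots,x_g$ distinct. This is a locally closed hypersurface, smooth over $\HH$.

\begin{definition}
A point $x$ of $\mathcal{S}(\C)$ is \textit{good} if the following hold.
\begin{enumerate}
\item[(a)] $z(x_i)\notin\{0,\infty,u_1,\dots,u_b\}$, and $z(x_i)\neq z(x_l)$ whenever $x_i\neq x_l$.
\item[(b)] $\phi\colon\mathcal{S}\to\mathcal{A}$ is etale at $x$.
\item[(c)] $\omega_x$ vanishes at no point over $u_1,\dots,u_b$.
\end{enumerate}
\end{definition}

These conditions are open in the classical topology.

\begin{lemma}\label{lem: good}
The hypersurface $\D$ contains a good point.
\end{lemma}

\begin{proof}
We work in one fiber. Condition (b) says that no nonzero form in the $g$-dimensional space $\phi^{\ast}H$ vanishes on the divisor $x$. At a general point of $X$, the vanishing orders of this space are $0,1,\dots,g-1$. Hence (a) and (b) hold on a dense Zariski open set of the fiber of $\D$.

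For (c), we fix $j$. By $G$-invariance it suffices to treat one point $r$ over $u_j$. Since $v$ generates $V$, we can choose $r$ so that the generator $\gamma$ of its inertia group satisfies $\gamma v\neq v$. Let $s$ be a coordinate at $r$ with $\gamma^{\ast}s=-s$. For $y$ close to $r$, we have
\begin{equation*}
\omega_y=\Bigl(\frac{v}{s-s(y)}+\frac{\gamma v}{s+s(y)}+O(1)\Bigr)ds
\end{equation*}
near $r$. Its value at $r$ is $(\gamma v-v)/s(y)+O(1)$, which is unbounded as $y\to r$. Hence the real-analytic function
\begin{equation*}
\omega_x(r)=2\omega_{x_1}(r)+\omega_{x_3}(r)+\cdots+\omega_{x_g}(r)
\end{equation*}
is not identically zero, and its zero set is nowhere dense.
\end{proof}

\subsection{Torsion divisors}\label{ssec: torsion}

Over a small ball in $\HH(\C)$, we trivialize $\mathcal{A}$ as a family of real tori with fiber $T$. Near a good point, $\phi$ then gives a map $\beta$ from $\mathcal{S}$ to $T$, which is a local diffeomorphism on each fiber of $\mathcal{S}\to\HH$. The level sets of $\beta$ are complex submanifolds, locally isomorphic to $\HH$. We call them \textit{leaves}.

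\begin{lemma}\label{lem: torsion}
There is a good point $x\in\D$ such that $\phi(x)$ is torsion and the leaf through $x$ is transverse to $\D$.
\end{lemma}

\begin{proof}
If a leaf is transverse to $\D$ at some good point, then $\beta|_{\D}$ is a submersion there. Since torsion points are dense in $T$, a nearby point of $\D$ has the required properties.

Suppose that there is no such point. As $\D$ is a complex hypersurface, the leaves are then tangent to $\D$ everywhere near a good point. So locally $\D=\beta^{-1}(R)$ for a submanifold $R\subset T$ of real codimension $2$. Let $o\in\HH(\C)$ be the image of the good point. For $o'$ near $o$, let $I_{o'}$ be the complex structure on ${\rm Lie}(T)$ given by $\mathcal{A}_{o'}$. Since $R$ is the image of the fiber $\D_{o'}$, its tangent spaces are complex hyperplanes for every $I_{o'}$.

For $I_o$, these are the hyperplanes spanned by $\phi'(x_1),\phi'(x_3),\dots,\phi'(x_g)$. A given hyperplane contains $\phi'(y)$ for only finitely many $y$, because $\phi^{\ast}$ is injective. Hence the hyperplanes in question fill an open set of the dual projective space $\proj^{g-1}$.

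We identify the dual of ${\rm Lie}(T)$ with $\C^g$ by $I_o$. Then $I_{o'}y\in\C y$ for all $y$ in an open set of $\C^g$. Write $I_{o'}y=Py+P'\bar{y}$ with complex matrices $P,P'$. The identity $(Py+P'\bar{y})\wedge y=0$ holds with $y$ and $\bar{y}$ as independent variables. Since $g\geq 2$, it forces $P'=0$ and $P$ to be scalar. Thus $I_{o'}=I_o$ by continuity. So the moduli map of $\mathcal{A}$ is constant, and the generic fiber can be defined over $\Qb$. This contradicts our assumption.
\end{proof}

We fix such a point and call it $x^0$. The leaf through $x^0$ is a branch of the inverse image of a torsion subscheme of $\mathcal{A}$. Hence it is a germ of an irreducible variety $B$ over $\Qb$ which is etale over $\HH$. We freely replace $B$ by an etale neighborhood of $x^0$, and denote by $x$ the tautological divisor over $B$. By transversality, $x$ is reduced at a general point of $B$.

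Since $\phi(x)$ is torsion, $D(x)$ is the divisor of a $V$-valued function on the generic fiber. By averaging we obtain
\begin{equation*}
w\in(\Qb(X_B)^{\times}\otimes V)^G
\end{equation*}
with horizontal divisor $D(x)$, where $X_B$ is the total space over $B$. The vertical part of ${\rm div}(w)$ lies in ${\rm Div}(B)\otimes V^G=0$. Thus $w$ restricts to every fiber, and there $\dlog w=\omega_x$, because the periods of $\dlog w$ are purely imaginary.

\subsection{A coframe}\label{ssec: coframe}

We rescale $z$ by a unit on $B$ so that $\prod_iz(x_i)=1$. This does not change the ratios $u_j/u_b$. Let $e_1,\dots,e_{g-1}$ be the remaining elementary symmetric functions of the $z(x_i)$. They are regular on $B$.

We choose sections $y_0$ and $y_{\infty}$ of $X_B$ over $0$ and $\infty$. The values $w(y_0)$ and $w(y_{\infty})$ lie in $\mathcal{O}(B)^{\times}\otimes V$ and are fixed by the respective inertia groups. In bases of the fixed subspaces they have $d=d_0+d_{\infty}$ coordinates, which we denote by $t_1,\dots,t_d$.

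For a tangent vector $\xi$ of $B$, we put $\eta(\xi)=(\tilde{\xi}\log w)\cdot\dlog z$. This is a $G$-invariant $V$-valued form, and Lemma \ref{lem: local} applies to its components. We choose $g$ periods of components, along loops avoiding the possible poles, which give a basis of $H^{\vee}$. Let $\sigma(\xi)\in H$ be the form with the same $g$ periods as $\eta(\xi)$. Then $\sigma$ is an $H$-valued holomorphic $1$-form on $B$ near $x^0$, and $\sigma(\xi)=\eta(\xi)$ whenever $\eta(\xi)$ is holomorphic. Let $\sigma_1,\dots,\sigma_g$ be its components in a frame of $H$.

\begin{lemma}\label{lem: coframe}
The forms
\begin{equation*}
de_1,\dots,de_{g-1},\quad \dlog t_1,\dots,\dlog t_d,\quad \sigma_1,\dots,\sigma_g
\end{equation*}
are a basis of the cotangent space of $B$ at $x^0$.
\end{lemma}

\begin{proof}
By \eqref{eqn: genus}, their number is $b-1=\dim B$. Let $\xi$ be killed by all of them.

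By Lemma \ref{lem: local} (2) and $G$-invariance, $\eta(\xi)$ is regular over $0$ and $\infty$. Near a point $\gamma x_i$, condition (a) shows that $w$ equals $P(z)\otimes\gamma v$ up to a unit. Here $P$ is the factor of $\prod_l(z-z(x_l))$ formed by the roots close to $z(x_i)$. The coefficients of $P$ are holomorphic functions of $e_1,\dots,e_{g-1}$. So $\eta(\xi)$ is regular there by Lemma \ref{lem: local} (3).

It follows that $\eta(\xi)$ is holomorphic, and therefore $\eta(\xi)=\sigma(\xi)=0$. Now Lemma \ref{lem: local} (1) and condition (c) give $\xi(u_j)=0$ for all $j$. Since the $u_j/u_b$ are coordinates on $B$, we conclude that $\xi=0$.
\end{proof}

\subsection{Completion of the proof}\label{ssec: completion}

We embed $\Qb(B)$ in $k$ over $\Qb(\HH)$, and order the points $x_i\in X(k)$. Put $f=\langle w,v\rangle$. The tame symbols of $\{f,z\}$ lie in the span of
\begin{equation*}
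z(x_1),\dots,z(x_{g-1}),\quad t_1,\dots,t_d.
\end{equation*}
The number of these constants is $m=g-1+d=\mu-g$. By the Jacobian formula for elementary symmetric functions, the corresponding form is
\begin{equation}\label{eqn: tau}
\tau=\pm\frac{de_1\wedge\cdots\wedge de_{g-1}\wedge\dlog t_1\wedge\cdots\wedge\dlog t_d}{\prod_{i<l}(z(x_i)-z(x_l))}.
\end{equation}
It is nonzero by Lemma \ref{lem: coframe}.

On the common kernel $N$ of the logarithmic derivatives of these constants, the form \eqref{eqn: eta} for $f$ equals $\langle\eta(\xi),v\rangle=\phi^{\ast}\sigma(\xi)$. By \S \ref{ssec: variation}, there is a cycle on $J(X)$, of degree $m+2p=n$, with invariant $\tau\wedge(\phi^{\ast}\sigma)^p$. The homomorphism $J(X)\to A$ induced by $\phi$ is surjective, so it has a section up to multiplication by an integer. Pulling back by this section and rescaling, we obtain $Z\in\CH^n(A,n)$ with
\begin{equation*}
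\delta_p(Z)=\tau\wedge\sigma^p.
\end{equation*}
The right side does not depend on the extension of $\eta|_N$, so near $x^0$ we may compute it with the form $\sigma$ of \S \ref{ssec: coframe}. By Lemma \ref{lem: coframe}, the product of $\sigma^p$ with the numerator of \eqref{eqn: tau} is nonzero at $x^0$. The denominator vanishes at $x^0$. Hence a branch of $\delta_p(Z)$ is unbounded near a point of $\HH(\C)$.

Now suppose that the image of $\delta_p$ has finite dimension. We choose frames of the cotangent bundle and the Hodge bundle over an open set of $\HH$. After shrinking $\HH$, the finitely many coefficients of a basis of the image are integral over $\mathcal{O}(\HH)$. The same is then true for every element of the image, so all their branches are locally bounded on $\HH(\C)$. This contradicts the construction above, applied to the shrunken $\HH$. The proof of Theorem \ref{thm: main} is complete. \qed

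\section{The Eisenstein series of weight $4$}\label{sec: Eisenstein}

In this section we prove Theorem \ref{thm: intro Eisenstein} by writing down a symbol. Let $C$ be the curve $y^2=\prod_{i=1}^6(x-a_i)$. Here $a_4,a_5,a_6$ are distinct rational numbers, and $a_1,a_2,a_3$ are algebraically independent. We put $a_{ij}=a_i-a_j$ and $\Delta=\prod_{i<j}a_{ij}$.

\subsection{The symbol}\label{ssec: symbol}

Let $\widehat{C}\to\proj^1$ be the $(\mathbb{Z}/2)^3$-cover defined by
\begin{equation*}
q_j^2=(x-a_{2j-1})/(x-a_{2j}),\qquad j=1,2,3.
\end{equation*}
It covers $C$ by $y=q_1q_2q_3(x-a_2)(x-a_4)(x-a_6)$. On $\widehat{C}\times\widehat{C}$ we mark the functions of the second factor with a prime, and put
\begin{equation*}
c_i=\frac{x-a_i}{x'-a_i},\qquad w_j=\frac{q_j-q_j'}{q_j+q_j'},\qquad \Xi=\Bigl\{w_1,w_2,w_3,\frac{c_2}{c_6},\frac{c_4}{c_6}\Bigr\}.
\end{equation*}

\begin{lemma}\label{lem: extension}
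The symbol $\Xi$ comes from a cycle in $\CH^5(C\times C,5)$.
\end{lemma}

\begin{proof}
Let $\widehat{C}^{\circ}$ and $C^{\circ}$ be the complements of the fibers over the $a_i$. On $\widehat{C}^{\circ}\times\widehat{C}^{\circ}$, the five entries are units outside the smooth divisor $x=x'$. The entry $c_2/c_6$ is a unit everywhere and equals $1$ on this divisor. So the residue of $\Xi$ vanishes, and $\Xi$ extends over $\widehat{C}^{\circ}\times\widehat{C}^{\circ}$.

A sign change of $q_j$ or of $q_j'$ inverts $w_j$, and so multiplies $\Xi$ by $-1$. We project the extension to this eigenspace. It then descends to a class on $C^{\circ}\times C^{\circ}$ which is odd for the hyperelliptic involution of each factor. The involution fixes $C-C^{\circ}$ pointwise, so the motives of $C^{\circ}$ and $C$ have the same odd part. Hence the class extends over $C\times C$.
\end{proof}

\subsection{The modular form}\label{ssec: psi4}

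We have
\begin{equation*}
\dlog w_1=\frac{c_2\,q_1/q_1'}{c_1-c_2}\dlog\frac{c_1}{c_2},\qquad c_1-c_2=\frac{a_{12}(x-x')}{(x'-a_1)(x'-a_2)},
\end{equation*}
and similarly for $w_2$ and $w_3$. Therefore
\begin{equation}\label{eqn: dlog Xi}
\dlog\Xi=\pm\frac{yy'}{a_{12}a_{34}a_{56}(x-x')^3}\,\Theta,\qquad \Theta=\bigwedge_{i=1}^5\dlog\frac{c_i}{c_6}.
\end{equation}
The form $\Theta$ is alternating in the six indices. The ratios $c_4/c_6$ and $c_5/c_6$ depend only on $x$ and $x'$, while $\partial\log c_i/\partial a_i=(x-x')/((x-a_i)(x'-a_i))$. This gives
\begin{equation*}
\Theta=\pm\frac{(x-x')^4}{y^2y'^2}\,\varpi\wedge dx\wedge dx',\qquad \varpi=a_{45}a_{46}a_{56}\,da_1\wedge da_2\wedge da_3.
\end{equation*}

We sum the cycles of Lemma \ref{lem: extension} over all orderings of the $a_i$, and push the sum forward to $A=J(C)$. Call the result $Z$. Up to sign, $(x-x')\,dx\wedge dx'/yy'$ is the pullback of the generator $\varepsilon=dx/y\wedge x\,dx/y$ of $\LL$. Hence, up to a nonzero constant,
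\begin{equation*}
\delta_2(Z)=I\cdot\frac{\varpi}{\Delta}\otimes\varepsilon,\qquad I=\Delta\sum_{\gamma\in\mathfrak{S}_6}\frac{{\rm sgn}(\gamma)}{a_{\gamma(1)\gamma(2)}\,a_{\gamma(3)\gamma(4)}\,a_{\gamma(5)\gamma(6)}}.
\end{equation*}

To identify this section, we let all six roots vary. The form $\varpi$ is the restriction of the contraction of $da_1\wedge\cdots\wedge da_6$ with a basis of $\mathfrak{sl}_2$. Thus $\varpi/\Delta$ and $\varepsilon^3$ are both symmetric nowhere vanishing sections of the pullback of $K_M\simeq\LL^{\otimes 3}$. Their ratio is a constant times a power of $\Delta$. Both are homogeneous of degree $-9$ under scaling of the roots, so the ratio is constant. Hence $\delta_2(Z)$ is a nonzero multiple of $I\varepsilon^4$.

The polynomial $I$ is symmetric, and each of its terms is a product of differences in which every index occurs four times. So $I$ is an invariant of binary sextics of degree $4$. It vanishes when three roots coincide. It is nonzero, because at $a_1=a_2$, $a_3=a_4$, $a_5=a_6$ exactly $48$ terms survive and they are equal.

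The invariants of degree $4$ are spanned by $I_2^2$ and $I_4$, where $I_2$ and $I_4$ are the Igusa--Clebsch invariants. Only the multiples of $I_4$ vanish on all sextics with a triple root. Hence $I$ is a nonzero multiple of $I_4$. By Igusa \cite{Ig}, the section $I_4\varepsilon^4$ is a nonzero multiple of $\psi_4$. This proves Theorem \ref{thm: intro Eisenstein}. \qed

\begin{thebibliography}{99}

\bibitem{ADFIO}Alexeev, V.; Donagi, R.; Farkas, G.; Izadi, E.; Ortega, A.
\textit{The uniformization of the moduli space of principally polarized abelian 6-folds.}
J. Reine Angew. Math. \textbf{761} (2020), 163--217.

\bibitem{ACZ}Andr\'e, Y.; Corvaja, P.; Zannier, U.
\textit{The Betti map associated to a section of an abelian scheme.}
Invent. Math. \textbf{222} (2020), 161--202.

\bibitem{Ay}Ayoub, J.
\textit{Les six op\'erations de Grothendieck et le formalisme des cycles \'evanescents dans le monde motivique. II.}
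Ast\'erisque \textbf{315} (2007).

\bibitem{BCV}Bardelli, F.; Ciliberto, C.; Verra, A.
\textit{Curves of minimal genus on a general abelian variety.}
Compositio Math. \textbf{96} (1995), 115--147.

\bibitem{Bea}Beauville, A.
\textit{Prym varieties and the Schottky problem.}
Invent. Math. \textbf{41} (1977), 149--196.

\bibitem{Bei}Beilinson, A.~A.
\textit{Higher regulators of modular curves.}
Contemp. Math. \textbf{55}, Part I, 1--34, AMS, 1986.

\bibitem{Bl}Bloch, S.
\textit{Higher regulators, algebraic K-theory, and zeta functions of elliptic curves.}
CRM Monograph Ser. \textbf{11}, AMS, 2000.

\bibitem{Co}Collino, A.
\textit{Griffiths' infinitesimal invariant and higher K-theory on hyperelliptic Jacobians.}
J. Algebraic Geom. \textbf{6} (1997), 393--415.

\bibitem{DJZ}Dokchitser, T.; de Jeu, R.; Zagier, D.
\textit{Numerical verification of Beilinson's conjecture for $K_2$ of hyperelliptic curves.}
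Compos. Math. \textbf{142} (2006), 339--373.

\bibitem{DM}Donagi, R.; Markman, E.
\textit{Spectral covers, algebraically completely integrable, Hamiltonian systems, and moduli of bundles.}
Lecture Notes in Math. \textbf{1620}, 1--119, Springer, 1996.

\bibitem{DK}Doran, C.; Kerr, M.
\textit{Algebraic K-theory of toric hypersurfaces.}
Commun. Number Theory Phys. \textbf{5} (2011), 397--600.

\bibitem{Fa}Fakhruddin, N.
\textit{Algebraic cycles on generic abelian varieties.}
Compositio Math. \textbf{100} (1996), 101--119.

\bibitem{GK}Goncharov, A.~B.; Kenyon, R.
\textit{Dimers and cluster integrable systems.}
Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{46} (2013), 747--813.

\bibitem{GG}Green, M.; Griffiths, P.
\textit{The regulator map for a general curve.}
Contemp. Math. \textbf{312}, 117--127, AMS, 2002.

\bibitem{HM}Harris, J.; Mumford, D.
\textit{On the Kodaira dimension of the moduli space of curves.}
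Invent. Math. \textbf{67} (1982), 23--86.

\bibitem{Ig}Igusa, J.
\textit{Modular forms and projective invariants.}
Amer. J. Math. \textbf{89} (1967), 817--855.

\bibitem{Ke}Kerz, M.
\textit{The Gersten conjecture for Milnor K-theory.}
Invent. Math. \textbf{175} (2009), 1--33.

\bibitem{Ma}Ma, S.
\textit{Siegel modular forms arising from higher Chow cycles.}
arXiv preprint, 2025.

\bibitem{MVW}Mazza, C.; Voevodsky, V.; Weibel, C.
\textit{Lecture notes on motivic cohomology.}
Clay Math. Monogr. \textbf{2}, AMS, 2006.

\bibitem{NR}Nagaraj, D.~S.; Ramanan, S.
\textit{Polarisations of type $(1,2,\dots,2)$ on abelian varieties.}
Duke Math. J. \textbf{80} (1995), 157--194.

\bibitem{No}Nori, M.
\textit{Algebraic cycles and Hodge theoretic connectivity.}
Invent. Math. \textbf{111} (1993), 349--373.

\end{thebibliography}
\end{document}
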